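\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\restate}[2]{\par\medskip\noindent{\bf Theorem \ref{#1}.} {\it #2}\par\medskip}
\newcommand{\bfheading}[1]{\par\smallskip\noindent{\bf #1}}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Hyp}{\mathbf H^2}
\newcommand{\TT}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Uniform cubes in Teichm\"uller space]{Cochain estimates and uniform cubes in Teichm\"uller space}
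\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that near every point of every Teichm\"uller space of finite type, the Teichm\"uller metric is a sup metric up to a universal multiplicative constant. Each tangent space is uniformly isomorphic, as a real normed space, to $\ell^\infty_{6g-6+2p}$, and each ball of radius below a universal bound is uniformly bi-Lipschitz homeomorphic to a cube. The constants depend neither on the topology of the surface nor on its geometry, and no curve is assumed to be short. The proof models the tangent space by twisted cochains and cancels the error in this model against differentials concentrated along a sparse geodesic graph.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $p$ punctures and negative Euler characteristic. Give its Teichm\"uller space $\TT(S)$ the Teichm\"uller metric, and write $d=6g-6+2p$ for its real dimension. Minsky's product region theorem \cite{Min} says that where a system of curves is short, this metric agrees up to an additive constant with the sup metric on a product, with one factor for each short curve and one for the rest of the surface.

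The theorem suggests a question. Is the sup metric a feature of degenerating surfaces, or of the Teichm\"uller metric itself? For a fixed $S$ and at bounded scales there is nothing to ask, since any two $d$-dimensional normed spaces are isomorphic with distortion at most $d$. The question acquires content when the constants must be independent of $S$. In large genus there are surfaces on which every closed geodesic has length at least a constant times $\log g$ \cite{BuS}. These lie arbitrarily far from all product regions, and have no evident pieces that could be deformed independently.

We prove that the sup metric is nevertheless the correct local model everywhere.

\restate{linear}{There is a universal constant $K$ such that, for every $S$ and every $X\in\TT(S)$, there is a real linear isomorphism $L:T_X\TT(S)\to\R^d$ with
$$\|v\|\le \max_{1\le j\le d}|L_j(v)|\le K\|v\|$$
for all $v$, where $\|v\|$ is the Teichm\"uller norm.}

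Dually, the integrable holomorphic quadratic differentials on $X$ form a real normed space which is $K$-isomorphic to $\ell^1_d$. The metric form of the result is as follows.

\restate{cube}{There are universal constants $r_0>0$ and $K'$ such that, for every $S$, every closed ball of radius $r\le r_0$ in $\TT(S)$ is $K'$-bi-Lipschitz homeomorphic to the cube $[-r,r]^d$ with the sup metric. A ball of any radius $r$ embeds in $\ell^\infty_d$ with bi-Lipschitz constant depending only on $r$.}

These statements complement Minsky's and do not imply it: his error is additive and valid at all scales, while ours is multiplicative and concerns bounded scales. Our isomorphisms are also only real linear. We do not know whether they can be made complex linear; see \S\ref{remarks}.

\bfheading{Earlier work.}
Fletcher \cite{Fl} proved that every infinite-dimensional Teichm\"uller space is locally bi-Lipschitz to $\ell^\infty$. To our knowledge the question of universal constants goes back, in its complex linear form, to that paper and the survey \cite{FM}. Fletcher's proof uses Pe\l czy\'nski's decomposition method \cite{Pe}, which needs infinitely many spare dimensions and so does not apply to finite type. Alessandrini, Liu, Papadopoulos, Su and Sun \cite{ALPSS} showed that Fenchel--Nielsen coordinates are locally bi-Lipschitz to a sup metric, with constants that depend on an upper bound for the lengths of the pants curves. The surfaces of \cite{BuS} admit no uniform such bound. Fletcher, Kahn and Markovic \cite{FKM} compare a ball in $\TT(S)$ with a subset of the tangent space, uniformly in the genus. This leaves the shape of the tangent norm undetermined.

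It is classical that the tangent spaces have uniformly bounded projection constants. Whether that property alone forces a normed space to be close to $\ell^\infty_d$ is the finite-dimensional $P_\lambda$ problem \cite[Problem 23]{LS}. Bourgain \cite{Bou} showed that it forces a large \emph{subspace} to be close to $\ell^\infty$. Theorem \ref{linear} gives the full conclusion for the spaces of Teichm\"uller theory, by an argument that uses the surface in an essential way.

\bfheading{Proofs.}
We identify the tangent space with a space $\HH$ of closed 1-forms with values in a flat bundle, modulo exact forms. After triangulating, a form becomes a cochain, and cochains carry a sup norm. To get coordinates one must remove the gauge freedom at the vertices and the cocycle conditions at the faces. A spanning tree and a dual spanning tree do this algebraically, but parallel transport along them destroys all estimates. If the trees are cut into pieces of size about $M$, the estimates survive, at the price of a few unwanted dimensions for each piece. We thus obtain $\ell^\infty$ only after adding about $|\chi(S)|/M$ dimensions.

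To remove them, we first split off from $\HH$ a subspace $W$ which is itself a copy of $\ell^\infty$, of dimension proportional to $|\chi(S)|$. We choose $W$ so that the tree argument applies to $\HH/W$. For $M$ large, $W$ can then supply the dimensions that had to be added. This is a finite version of Pe\l czy\'nski's absorption idea.

When there are many short curves, $W$ is spanned by their length and twist deformations, as in \cite{Min} and in McMullen's thick-thin decomposition of quadratic differentials \cite[\S4]{Mc}. When the injectivity radius is large, we replace the short curves by the edges of a sparse random geodesic graph.

\bfheading{Summary of contents.}
Section \ref{defs} sets up the model $\HH$. Section \ref{graphs} shows that, after a bounded deformation, every surface has many short curves or a large sparse graph. Section \ref{local} constructs $W$, and section \ref{main} gives the estimate for $\HH/W$. The two theorems are proved in section \ref{proofs}, and section \ref{remarks} discusses their scope.

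\section{Definitions and background}\label{defs}

Throughout, $C$ and $c$ denote positive universal constants, which may change from line to line. Two universal constants, a small $\ep\le 1/10$ and a large $R$, are subject to finitely many requirements stated below. The constants appearing in those requirements do not depend on $\ep$ or $R$.

\subsection{Normed spaces.}
All normed spaces are real, and direct sums carry the max norm. We write $E\approx F$ if there is an isomorphism $T:E\to F$ with $\|T\|\|T^{-1}\|\le C$, and $E\approx_M F$ if the bound may depend on $M$. The symbol $\ell^\infty$ with no index means $\ell^\infty_n$ for the appropriate finite $n$. A linear map is \emph{uniformly onto} if its norm is at most $C$ and each $y$ has a preimage of norm at most $C\|y\|$. In that case the quotient by its kernel is $\approx$ the target.

Call $E$ \emph{injective} if every operator into $E$, defined on a subspace of a normed space, extends to the whole space with its norm increased by a factor at most $C$. The spaces $\ell^\infty_n$ and $L^\infty$ are injective. The property passes to uniformly isomorphic spaces, to direct sums, and to ranges of projections of norm at most $C$. Extending the identity map of $E$ gives the following.

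\begin{lemma}\label{split}
If $E\subset F$ are finite-dimensional and $E$ is injective, then $F\approx E\oplus F/E$. If $F$ is also injective, so is $F/E$.
\end{lemma}

\subsection{The Teichm\"uller norm.}\label{bers}
We regard $X\in\TT(S)$ as a complete hyperbolic surface, of area $2\pi N$ where $N=|\chi(S)|$. We assume $d>0$. For a quadratic differential $\phi$, let $|\phi|$ be its pointwise hyperbolic norm. Let $B(X)$ be the space of holomorphic $\phi$ with $\|\phi\|=\sup|\phi|<\infty$. We use the following standard facts; see \cite{GL}, and \cite{FKM} for the bi-Lipschitz bound.

\begin{enumerate}
\item[(a)] Harmonic Beltrami differentials give $T_X\TT(S)\approx B(X)$.
\item[(b)] The $L^2$-orthogonal projection from bounded measurable quadratic differentials onto $B(X)$ has norm at most 3 for the sup norm. In particular $B(X)$ is injective.
\item[(c)] Let $\beta:\TT(S)\to B(\bar X)$ be the Bers embedding, with $\beta(X)=0$. It is holomorphic and $\|\beta\|\le C$. The image of the unit ball about $X$ contains the ball of radius $c$ about $0$. On the ball of radius $r$ about $X$, $\beta$ is bi-Lipschitz with a constant depending only on $r$.
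\end{enumerate}

Differentiating $\beta$ at $X$ and at $X'$ gives
\begin{equation}\label{move}
T_X\TT(S)\approx_r T_{X'}\TT(S)\qquad\text{if } d_{\TT}(X,X')< r.
\end{equation}

\subsection{Forms with values in Minkowski space.}
View $\Hyp$ as the hyperboloid in $\R^{2,1}$, with Lorentz form $\ip\cdot\cdot$. The deck group of $X$ acts on $\R^{2,1}$, giving a flat bundle over $X$. All sections, forms and cochains take values in this bundle.

At $x\in\Hyp$, write a vector as $Y=v+hx$ with $v\in T_x\Hyp$, and set $|Y|_x^2=|v|^2+h^2$. Then $|\ip Y{Y'}|\le|Y|_x|Y'|_x$ and $|Y|_y\le e^{d(x,y)}|Y|_x$. Sections and forms are given the resulting sup norms. Two kinds of vector will matter.

\begin{itemize}
\item If $u$ is a unit tangent vector at $x$, then $x+u$ has norm $\sqrt2e^{-t}$ at time $t$ along the ray with direction $u$.
\item An oriented geodesic has a constant left unit normal $a\in\R^{2,1}$, whose norm at distance $r$ from the geodesic is $\sqrt{\cosh 2r}$.
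\end{itemize}

We shall often use the following consequence of area comparison. If the points $y_k\in\Hyp$ are $c$-separated, then for every $x$ and $w\ge0$,
\begin{equation}\label{sum}
\sum_{d(x,y_k)\ge w}e^{-2d(x,y_k)}\le Ce^{-w}.
\end{equation}
Passing to nearest points gives the same bound for a $c$-separated family of closed sets.

\begin{lemma}\label{ray}
Every smooth section $s$ over $X$ satisfies $\|s\|\le\sqrt2\|ds\|$.
\end{lemma}

\begin{proof}
Suppose that the ray from $x$ with direction $u$ returns to a compact subset of $X$ at arbitrarily large times. At those times $\ip s{x+u}$ tends to $0$. Integrating along the ray gives $|\ip{s(x)}{x+u}|\le\sqrt2\|ds\|$. Such directions are dense, and $\max_u|\ip Y{x+u}|\ge|Y|_x$.
\end{proof}

Let $\ZZ$ be the space of bounded smooth closed 1-forms on $X$. Let $\HH$ be its quotient by the exact ones, with the quotient seminorm. Thus $\HH$ is a subspace of $H^1(X;\R^{2,1})$.

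\subsection{The thick-thin decomposition.}
Let $\gamma_1,\dots,\gamma_m$ be the primitive closed geodesics of length $\ell_i\le\ep$. We call them \emph{short}. By the collar lemma \cite{Bus} they are simple and disjoint, and the distance between distinct lifts of them tends to infinity as $\ep\to0$. Remove from $X$ the collar of each $\gamma_i$ bounded by equidistant curves of length 1, and the neighborhood of each cusp bounded by a horocycle of length 1. These regions are disjoint and form the \emph{thin part}. What remains is a compact, possibly disconnected surface $X_0$, on which $\inj\ge c$.

Orient $\gamma_i$, let $a_i$ be its unit normal, and put
$$\lambda_i(\omega)=\frac1{\ell_i}\int_{\gamma_i}\ip\omega{a_i}.$$
For closed $\omega$ this depends only on the cohomology class.

The parallel sections along a boundary circle $b$ of $X_0$ are the multiples of a single section $Y_b$, with $1\le|Y_b|\le\sqrt2$ on $b$. For a collar we take $Y_b=\ell_ia_i$. For a cusp we take a null vector, whose norm tends to $0$ in the cusp.

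\begin{lemma}\label{circle}
Let $\omega$ be a closed 1-form on the closure of the thin part, bounded by 1, with $\lambda_i(\omega)=0$ for all $i$. Then along each boundary circle $b$, $\omega$ has a primitive bounded by $C$ and depending linearly on $\omega$. For circles that bound cusps, the hypothesis on the $\lambda_i$ is not needed.
\end{lemma}

\begin{proof}
We have $\int_b\ip\omega{Y_b}=0$, as one sees by moving $b$ to the core of the collar or out the cusp. Let $h$ be the holonomy of $b$. A primitive with initial value $s_0$ closes up exactly when $(h-1)s_0$ equals the integral of $\omega$ over one period of a lift of $b$. This integral has norm at most $C$, and it lies in $Y_b^\perp$, which is the image of $h-1$.

Up to isometry, $h$ is the motion by unit length along a curve of constant curvature in $[\sqrt{1-\ep^2},1]$. On this compact family $h-1$ has constant rank 2. The solution $s_0$ of least norm is therefore uniformly bounded.
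\end{proof}

For a holomorphic quadratic differential $\phi$, let $A_\phi$ be the traceless symmetric endomorphism of the tangent bundle with $\ip{A_\phi u}u=\operatorname{Re}\phi(u,u)$. Set $\omega_\phi(u)=A_\phi u\in\R^{2,1}$. Since $A_\phi$ is symmetric and satisfies the Codazzi equation, $\omega_\phi$ is closed. Moreover $|\omega_\phi|=|\phi|$, and along a geodesic with unit tangent $u$ and normal $a$,
\begin{equation}\label{pair}
\ip{\omega_\phi(u)}a=-\operatorname{Im}\phi(u,u).
\end{equation}
The next lemma is the Eichler--Shimura isomorphism, in the language of Codazzi tensors (compare \cite{BS}), with bounds.

\begin{lemma}\label{ES}
The map $\phi\mapsto[\omega_\phi]$ is an isomorphism $B(X)\to\HH$, and both it and its inverse have norm at most $C$. Hence $\HH\approx T_X\TT(S)$, and $\HH$ is injective.
\end{lemma}

\begin{proof}
Given $\omega\in\ZZ$, take the traceless symmetric part of its tangential component, regard it as a quadratic differential, and project to $B(X)$. Call the result $P\omega$. By \S\ref{bers}(b), $\|P\|\le C$, and clearly $P\omega_\phi=\phi$.

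If $\omega=ds$, then $s=v+hx$ is bounded by Lemma \ref{ray}. The tangential component of $\omega$ is $\nabla v+h\,\mathrm{Id}$. Each $A_\phi$ is traceless and divergence free, so integration by parts on the complete finite-area surface $X$ gives $P\omega=0$. Thus $P$ descends to a bounded left inverse on $\HH$.

By Lemma \ref{circle}, classes in $\HH$ vanish on the cusps. So $\HH$ lies in the parabolic cohomology, whose dimension is $d=\dim B(X)$ \cite[Chapter 8]{Sh}. The left inverse is therefore an inverse.
\end{proof}

\section{Short curves and sparse graphs}\label{graphs}

A \emph{sparse graph} in $X$ is a finite embedded graph $G$, possibly empty, with geodesic edges and no isolated vertices, whose vertex set $\VV$ and edge set $\EE$ satisfy the following.
\begin{enumerate}
\item[(G1)] Each edge has length in $[R-1,R]$, and $\inj\ge100R$ on $G$.
\item[(G2)] The midpoint $x_e$ of each edge $e$ is at distance at least $R/10$ from all other edges. Edges with no common endpoint are at distance at least 1.
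\item[(G3)] $|\EE|\ge100|\VV|$.
\end{enumerate}
Such a graph is at distance at least $99R$ from the thin part.

\begin{lemma}\label{girth}
For $R$ large, each simple cycle of a sparse graph has at least $200$ edges.
\end{lemma}

\begin{proof}
For a cycle which is not null-homotopic this follows from (G1). A null-homotopic simple cycle with $j$ edges bounds a disk of area less than $\pi j$. By (G2) the disk contains $j$ disjoint half-disks of radius $R/20$, centered at the midpoints. Each has area greater than $\pi$, a contradiction.
\end{proof}

\begin{proposition}\label{many}
For $R$ large there is a universal $\eta>0$ with the following property. Every $X$ is within Teichm\"uller distance $C$ of a surface which has either at least $\eta N$ short geodesics, or a sparse graph with at least $\eta N$ edges.
\end{proposition}

\begin{proof}
Put $L=101R$.

\bfheading{Case 1: $\inj\ge L$ on at least half the area.}
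We use the probabilistic deletion method. Take a Poisson process on $X$ of intensity $\nu=2000e^{-R}$. Join two of its points if their distance lies in $[R-1,R]$ and $\inj\ge L$ at one of them. These edges satisfy (G1). The annulus with radii $R-1$ and $R$ has area at least $e^R$, so the expected number of edges is at least $\frac12\nu^2\pi Ne^R=1000\pi\nu N$. The expected number of points is $2\pi\nu N$.

Call an edge $e$ \emph{bad} if another edge comes within $R/10$ of $x_e$, or if an edge with no endpoint in common with $e$ comes within 1 of $e$. Condition on the endpoints of $e$. The remaining points still form a Poisson process, and by (G1) we may compute in $\Hyp$.

A segment of length at most $R$ which meets a ball of radius $w$ lies in the concentric ball of radius $w+1$ at some integer time. By invariance of the Liouville measure, the pairs of points at distance at most $R$ whose segment meets the ball have measure at most $CRe^{w+R}$. So the expected number of edges that meet the ball and share no endpoint with $e$ is at most $CRe^{w-R}$. Apply this to the ball of radius $R/10$ about $x_e$, and to at most $R+1$ balls of radius 2 covering the 1-neighborhood of $e$. Also, from an endpoint of $e$ the first ball subtends an angle at most $Ce^{-2R/5}$. Altogether $e$ is bad with probability at most
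$$C\big(Re^{-9R/10}+R^2e^{-R}+e^{-2R/5}\big),$$
which is less than $1/2$ for $R$ large.

Delete the bad edges, and then the isolated vertices. The remaining graph is embedded and satisfies (G1) and (G2). The expectation of $|\EE|-100|\VV|$ is at least $300\pi\nu N$. Some outcome is therefore a sparse graph with at least $\nu N$ edges.

\bfheading{Case 2: $\inj<L$ on at least half the area.}
Let $\Lambda\ge2L$ be a universal constant, chosen below. Take a maximal family of disjoint simple closed geodesics of length at most $\Lambda$, and let $n$ be its size. Let $U$ be the set of points lying on a loop of length at most $\Lambda$ that is homotopic to a simple closed geodesic.

We claim that $\Area(U)\le Cn$. A loop homotopic to $\gamma$, through a point at distance $r$ from $\gamma$ in the annular cover, has length $l$ with $\sinh(l/2)\ge\cosh r\,\sinh(\ell(\gamma)/2)$. So each member of the family accounts for area at most $4\sinh(\Lambda/2)$. Any other simple closed geodesic $\gamma$ of length at most $\Lambda$ crosses a member of the family. The collar lemma then gives $\ell(\gamma)\ge c$, hence $r\le C$, and the corresponding points of $U$ lie within $C$ of the family. This proves the claim.

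Next we show that $\Area(U)\ge cN$. The shortest essential loop through a point is simple. So a point with $\inj<L$ lies in $U$, or on a loop of length less than $2L$ around a cusp. Points of the second kind cover area at most $2p\sinh L$. We are therefore done unless $p\ge\eta_1N$, where $\eta_1=\pi/(4\sinh L)$.

Suppose $p\ge\eta_1N$, and define $r$ by $e^r=4\pi/\eta_1$. Expand the standard neighborhood of a cusp at unit speed. Call the cusp \emph{isolated} if, up to time $2r$, this neighborhood touches neither itself nor the standard neighborhood of another cusp. The neighborhoods of the isolated cusps at time $r$ are embedded and disjoint, and each has area $e^r$. So at most $p/2$ cusps are isolated.

At any other cusp, the first contact gives a simple essential arc of length at most $4r$ from its standard neighborhood to that of the same or another cusp. A regular neighborhood of this arc and the cusp neighborhoods at its ends is a pair of pants. Since $d>0$, one of its boundary curves is homotopic to a simple closed geodesic. This curve has length at most $8r+3$. With $\Lambda=\max(2L,8r+6)$, the set $U$ contains the points of our cusp neighborhood within distance 1 of its boundary. Hence $\Area(U)\ge cp\ge cN$.

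We conclude that $n\ge cN$. Insert a flat cylinder of modulus $\pi/\ep$ along each of the $n$ curves. On the new Riemann surface these curves have hyperbolic length at most $\ep$. On $X$ they have disjoint collars of modulus at least $c$, and stretching these collars gives a $C$-quasiconformal map to the new surface.
\end{proof}

\section{Basic estimates for localized differentials}\label{local}

In this section and the next, fix $X$ and a sparse graph $G$ in $X$, possibly empty. Let $J=\{1,\dots,m\}\sqcup\EE$.

To a lift of $\gamma_i$, placed on the imaginary axis of the upper half-plane, associate the differential $dz^2/z^2$. Its norm at distance $r$ from the axis is $\cosh^{-2}r$. Let $\phi_i$ be the sum of these differentials over all lifts, and let $\psi_i=-\sqrt{-1}\,\phi_i$.

Orient each $e\in\EE$. To a lift of $e$, placed on the real axis of the unit disk with midpoint $0$, associate $-4\sqrt{-1}\,dz^2$. Its norm at distance $r$ from $0$ is $\cosh^{-4}(r/2)$. Let $\psi_e$ be the sum over all lifts. With $a_e$ the unit normal of $e$, put
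$$\lambda_e(\omega)=\frac38\int_e\ip\omega{a_e}.$$
We now have a map $\lambda=(\lambda_j)_{j\in J}$ from bounded 1-forms to $\ell^\infty(J)$, of norm at most $C$.

\begin{lemma}\label{dominance}
For $\ep$ small and $R$ large the following holds. If $t_j$ and $u_i$ are real numbers whose largest absolute value is 1, then $\Phi=\sum_{j\in J} t_j\psi_j+\sum_{i\le m} u_i\phi_i$ satisfies
$$\tfrac12\le\|\Phi\|\le C\qquad\text{and}\qquad |\lambda_j(\omega_\Phi)-t_j|\le\tfrac12\quad(j\in J).$$
\end{lemma}

\begin{proof}
Call the lifts of the $\gamma_i$ and of the $x_e$ \emph{centers}. In $\Hyp$, $\Phi$ is a sum with one term for each center, of norm at most $Ce^{-2r}$ at distance $r$ from that center. The centers are $w$-separated, where $w\to\infty$ as $\ep\to0$ and $R\to\infty$. By \eqref{sum}, $\|\Phi\|\le C$, and on any center the other terms total at most $Ce^{-w}$.

On its own center a term has norm $|t_e|$ or $(t_i^2+u_i^2)^{1/2}$. This gives the lower bound. Together with \eqref{pair}, it also gives $|\lambda_i(\omega_\Phi)-t_i|\le Ce^{-w}$.

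A lift of $e$ is at distance at least $R/10$ from every center other than its own midpoint. The other terms therefore contribute at most $CRe^{-R/10}$ to $\lambda_e(\omega_\Phi)$. Since $\int_\R\cosh^{-4}(r/2)\,dr=8/3$, the term at the midpoint contributes $t_e+O(e^{-R})$.
\end{proof}

Let $W\subset\HH$ be the span of the classes of the $\omega_{\psi_j}$ and the $\omega_{\phi_i}$, and let $\Tw$ be the span of the latter alone. By Lemmas \ref{ES} and \ref{dominance},
\begin{equation}\label{W}
W\approx\ell^\infty_{2m+|\EE|}.
\end{equation}
The map $t\mapsto\lambda(\sum t_j\omega_{\psi_j})$ is within $1/2$ of the identity. Inverting it gives a linear map $\sigma:\ell^\infty(J)\to\ZZ$, onto the span of the $\omega_{\psi_j}$, such that
\begin{equation}\label{sigma}
\lambda\sigma=\mathrm{id},\qquad\|\sigma\|\le C,\qquad \operatorname{dist}([\sigma t],\Tw)\ge c\|t\|.
\end{equation}

The next lemma is a form of Wolpert's formula for the twist deformation \cite{Wo}.

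\begin{lemma}\label{twist}
The space $\Tw$ consists exactly of the classes that vanish on $X_0$. The functionals $\lambda_1,\dots,\lambda_m$ vanish on $\Tw$.
\end{lemma}

\begin{proof}
Let $f$ be a smooth function of the signed distance $r$ to $\gamma_i$, equal to 0 for $r\le-1$ and to 1 for $r\ge1$. The first cohomology of the collar relative to its boundary is spanned by $a_i\,df$, and that of a cusp neighborhood is zero. So the classes vanishing on $X_0$ are spanned by the $[a_i\,df]$. All of $\lambda_1,\dots,\lambda_m$ vanish on these.

Near a lift $\gamma(t)$ of $\gamma_i$ with normal $a$, use the coordinates $x=\gamma(t)\cosh r+a\sinh r$, and put $\theta=\int_0^r ds/\cosh s$. Then $dz^2/z^2=(dt+\sqrt{-1}\,d\theta)^2$, and the associated form is
$$\frac{\gamma'(t)}{\cosh r}\,dt-\frac{\gamma(t)\sinh r+a\cosh r}{\cosh^2r}\,dr
=d\Big(\frac{\gamma(t)}{\cosh r}-\theta a\Big).$$
As $r\to\pm\infty$, the section $\gamma(t)/\cosh r-\theta a+\pi(f-\frac12)a$ equals $(\gamma(t)\pm a)/\cosh r+O(e^{-3|r|})a$. Its norm is therefore $O(e^{-2|r|})$. By \eqref{sum} we may sum it over all lifts, and the sum is a primitive of $\omega_{\phi_i}+\pi a_i\,df$ on $X$.
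\end{proof}

\section{The main cochain estimate}\label{main}

\begin{theorem}\label{stable}
For every integer $M\ge1$ there is an integer $k\le|\EE|/10+CN/M$ such that
$$(\HH/W)\oplus\ell^\infty_k\approx_M\ell^\infty.$$
\end{theorem}

We shall define one space of cochains and compute it in two ways.

\bfheading{The cochain model.}
Fix a triangulation of $X_0$ by small smooth triangles, uniformly bi-Lipschitz to a standard one, with $G$ in the 1-skeleton. This is possible because $X_0$ and $G$ have bounded geometry: the injectivity radius, the curvature of the boundary, the separation of disjoint edges and boundary circles, and the angles of $G$ are all controlled, the last by (G2). The valences are at most $C$, and there are at most $CN$ simplices. After a barycentric subdivision, the interior vertices in each component of $X_0$ span a connected graph, and each boundary circle is joined by an edge to an interior vertex.

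Give cochains the sup norm, measuring the value on a simplex at one of its vertices. Let $C^2$ be the space of all 2-cochains, and $C^1$ the space of 1-cochains that vanish on $\partial X_0$. Let $C^0$ be the space of 0-cochains $s$ with $\delta s\in C^1$. On each boundary circle $b$, such an $s$ is a multiple of $Y_b$. Let $Z\subset C^1$ be the space of cocycles. For $z\in C^1$ put
$$\lambda_e(z)=\frac38\sum_{f\subset e}\ip{z(f)}{a_e},$$
where $f$ runs over the edges of the triangulation in $e$, oriented along $e$. This defines $\lambda z\in\ell^\infty(\EE)$, which we regard as an element of $\ell^\infty(J)$ by extending by zero.

To pass from cochains to forms we use Whitney's construction \cite{Wh}. Take a smooth partition of unity $\{\chi_v\}$ on $X_0$, with bounded gradients, subordinate to the open stars of the vertices. For $z\in Z$ set
$$wz=\sum_{\text{edges }uv}z(uv)(\chi_u\,d\chi_v-\chi_v\,d\chi_u).$$
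This form is closed, has edge integrals $z$, and vanishes near $\partial X_0$. Extending by zero gives a map $w:Z\to\ZZ$ of norm at most $C$.

In the other direction, let $\omega$ be a 1-form which is bounded on the 1-skeleton and the thin part, closed on the thin part, and satisfies $\lambda_i(\omega)=0$ for $i\le m$. Let $s$ be the 0-cochain given on $\partial X_0$ by the primitives of Lemma \ref{circle}, and zero elsewhere. Define $I\omega\in C^1$ to be the cochain of edge integrals of $\omega$, minus $\delta s$. The map $I$ is linear, has norm at most $C$, and satisfies $\lambda I\omega=\lambda\omega$.

By de Rham's theorem on $X_0$ and Lemma \ref{twist},
\begin{align}
&\text{for $z\in Z$:}\quad [wz]\in\Tw\iff z\in\delta C^0,\label{dr1}\\
&\text{for $\omega\in\ZZ$ with $\lambda_1(\omega)=\dots=\lambda_m(\omega)=0$:}\quad I\omega\in Z,\ \ [wI\omega]-[\omega]\in\Tw.\label{dr2}
\end{align}

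\begin{lemma}\label{exact}
{\rm(i)} For $s\in C^0$ we have $\|s\|\le C\|\delta s\|$.

{\rm(ii)} The map $\delta:C^1\cap\ker\lambda\to C^2$ is uniformly onto.
\end{lemma}

\begin{proof}
(i) The section $\tilde s=\sum\chi_vs(v)$ agrees with $s$ at the vertices, and $d\tilde s=w\delta s$ on $X_0$. Near a boundary circle $b$ it equals $\kappa_bY_b$, with $|\kappa_b|\le\|s\|$. Extend it as a parallel section over each cusp. Over a collar, interpolate between the two multiples of $\ell_ia_i$ within distance 1 of the core, where $|\ell_ia_i|\le2\ep$. This can be done with $|d\tilde s|\le4\ep\|s\|$. Lemma \ref{ray} gives
$$\|s\|\le\sqrt2\max\big(C\|\delta s\|,\,4\ep\|s\|\big),$$
and $4\sqrt2\,\ep<1$.

(ii) Let $Y=v+hx$ be a vector at $x\in\Hyp$. In polar coordinates $(r,u)$ about $x$, with angular form $du$, consider
$$\Big(\frac h{2\pi}+\frac{\ip vu}\pi\Big)(x+u)\,du.$$
This form is closed away from $x$, since it is pulled back from the circle of directions. Its period around $x$ is $Y$. Its norm at distance $r$ is at most $C|Y|_xe^{-r}/\sinh r$.

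Now let $y\in C^2$. In each triangle $\tau$ choose a point at distance at least $c$ from $\partial\tau$. Sum the forms above over all lifts of these points, with $Y=y(\tau)$. By \eqref{sum} the result is a form $\omega$ on $X$, closed away from the chosen points, and bounded by $C\|y\|$ on the 1-skeleton and the thin part. Its integral around $\partial\tau$ is $y(\tau)$. Then $I(\omega-\sigma\lambda\omega)$ lies in $\ker\lambda$, has coboundary $y$, and has norm at most $C\|y\|$.
\end{proof}

Let $A$ be a set of interior vertices containing $\VV$, and let $B$ be a set of triangles. Define
\begin{align*}
C^0_A&=\{s\in C^0: s=0\text{ on }A\},\\
C^1_B&=\{z\in C^1:\lambda z=0,\ \delta z=0\text{ outside }B\}.
\end{align*}
The sum defining $\lambda_e(\delta s)$ telescopes to the endpoints of $e$, so $\delta C^0_A\subset C^1_B$. The space we shall compute is
$$F(A,B)=C^1_B/\delta C^0_A.$$

\bfheading{Comparison with the tangent space.}

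\begin{lemma}\label{first}
For all such $A$ and $B$, we have $F(A,B)\approx(\HH/W)\oplus\ell^\infty_{3|A|+3|B|}$.
\end{lemma}

\begin{proof}
Let $Z'=Z\cap\ker\lambda$, and let $\pi:Z'\to\HH/W$ send $z$ to the class of $wz$. This map is uniformly onto, since by \eqref{dr2} the class of $\omega\in\ZZ$ is the image of $I(\omega-\sigma\lambda\omega)$.

To identify its kernel, define
$$D:C^0\to Z',\qquad Ds=\delta s-I\sigma\lambda\delta s.$$
Then $\|D\|\le C$, and $D=\delta$ on $C^0_A$. By \eqref{dr1} and \eqref{dr2},
\begin{equation}\label{D}
[wDs]\equiv-[\sigma\lambda\delta s]\pmod\Tw.
\end{equation}
In particular $\pi D=0$. By \eqref{D} and \eqref{sigma} we have $\|\lambda\delta s\|\le C\|Ds\|$. It follows that $\|\delta s\|\le C\|Ds\|$, and Lemma \ref{exact}(i) gives $\|s\|\le C\|Ds\|$.

Conversely, suppose $\pi z=0$. Then $[wz]\equiv[\sigma t]$ modulo $\Tw$, for some $t\in\ell^\infty(J)$. The functionals $\lambda_1,\dots,\lambda_m$ vanish on $wz$ and on $\Tw$, so $t_1=\dots=t_m=0$. By \eqref{dr2} and \eqref{dr1}, $z-I\sigma t=\delta s$ for some $s\in C^0$. Applying $\lambda$ gives $t=-\lambda\delta s$, so $z=Ds$.

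Thus $D$ is an isomorphism onto $\ker\pi$, bounded in both directions by $C$. The space $F'=Z'/\delta C^0_A$ therefore has the subspace
$$\ker\pi/\delta C^0_A\approx C^0/C^0_A\approx\ell^\infty_{3|A|},$$
with quotient $\approx\HH/W$. By Lemma \ref{split}, $F'\approx(\HH/W)\oplus\ell^\infty_{3|A|}$. The same lemma, with Lemma \ref{ES} and \eqref{W}, shows that $\HH/W$ is injective. Hence $F'$ is injective.

Finally, by Lemma \ref{exact}(ii), $\delta$ maps $F(A,B)$ uniformly onto the 2-cochains supported on $B$. Its kernel is $F'$. Lemma \ref{split} gives $F(A,B)\approx F'\oplus\ell^\infty_{3|B|}$.
\end{proof}

\bfheading{Finding coordinates.}
The second computation is a bounded version of the tree-cotree decomposition of a surface \cite{Epp}.

\begin{lemma}\label{second}
For every $M\ge1$ one can choose $A$ and $B$ so that $F(A,B)\approx_M\ell^\infty$ and
$$|A|+|B|\le2|\VV|+|\EE|/100+CN/M.$$
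\end{lemma}

\begin{proof}
The space $F(A,B)$ is the direct sum, with the max norm, of the corresponding spaces for the components $P$ of $X_0$. We treat each $P$ separately. If $P$ misses $G$ and has at most $M$ triangles, we put no element of $A$ or $B$ in $P$. Its summand has dimension at most $CM$, so it is $\approx_M\ell^\infty$ by Auerbach's lemma. At most $CN/M$ other components miss $G$.

In each remaining component $P$ we construct two forests. In each edge $e$ of $G\cap P$ choose an edge $f_e$ of the triangulation. Removing the $f_e$ from $G\cap P$ leaves a forest with exactly one point of $\VV$ in each tree. Extend it to a forest with the same property that spans the interior vertices of $P$. If $P$ misses $G$, take instead one tree spanning the interior vertices. Call the result $T$. For each boundary circle $b$ of $P$, choose an edge $f_b$ joining $b$ to an interior vertex.

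Consider the dual graph whose vertices are the triangles of $P$, two of them being joined across each common edge which is not in $G$ or $T$ and is not an $f_b$. If we collapse each boundary circle to a point, the excluded edges form the graph $G\cap P$ with trees attached, or a single tree. The dual graph therefore has as many components as $P\setminus G$.

If there is more than one such component, the edges of $G$ which have a given component on exactly one side form a nonzero cycle mod 2. By Lemma \ref{girth} this cycle has at least 200 edges. Each edge belongs to at most two of these cycles. So in all cases the dual graph has at most $1+|\EE_P|/100$ components, where $\EE_P$ is the set of edges of $G$ in $P$. Let $T^*$ be a maximal spanning forest of the dual graph.

At most $|\VV|$ components $P$ meet $G$. The total number of trees in all the forests $T$ and $T^*$ is thus at most $2|\VV|+|\EE|/100+CN/M$. A tree with $n$ vertices and valence at most $C$ can be cut into pieces with at most $CM$ vertices by deleting at most $n/M$ edges: root it, and repeatedly remove a minimal descendant subtree with at least $M$ vertices. Do this to $T$ and $T^*$, keeping their names. Choose a root in each piece, using the point of $\VV$ if the piece has one. Let $A$ be the set of roots of $T$, and $B$ the set of roots of $T^*$. The bound on $|A|+|B|$ follows.

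Call $z\in C^1_B$ \emph{normalized} on $P$ if it vanishes on $T$ and each $z(f_b)$ is perpendicular to $Y_b$, for the positive definite metric at the endpoint of $f_b$ on $b$. Given any $z\in C^1_B$, there is on $P$ a unique $s\in C^0_A$ for which $z-\delta s$ is normalized. To find it, sum $z$ along $T$ starting from the roots, and then choose the multiple of $Y_b$ on each $b$. Only paths with at most $CM$ edges are used, so $\|s\|\le C(M)\|z\|$. Hence the summand for $P$ is $\approx_M$ the space of normalized cochains on $P$.

A normalized cochain is specified freely by the following data:
\begin{enumerate}
\item its values on the non-boundary edges which are not in $T$, not dual to edges of $T^*$, and not among the $f_e$ or $f_b$;
\item its value on each $f_b$, which lies in a given plane;
\item the component of its value on each $f_e$ that is Lorentz-orthogonal to $a_e$.
\end{enumerate}
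Indeed, the equation $\lambda_e(z)=0$ determines the remaining component on $f_e$. It involves only edges in $e$, and none of these is dual to an edge of $T^*$. The equations $\delta z=0$ outside $B$ then determine the values on the edges dual to $T^*$, one edge at a time, working from the leaves to the roots.

Each value so determined is bounded by $C(M)$ times the sup norm of the data. Conversely the data are bounded by $C\|z\|$. The data range over a direct sum, with the max norm, of Euclidean spaces of dimension at most 3. Such a sum is $\approx\ell^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Take $A$ and $B$ from Lemma \ref{second}, put $k=3|A|+3|B|$, and apply Lemma \ref{first}. By (G3), $k\le9|\EE|/100+CN/M$.
\end{proof}

\section{The cube theorem}\label{proofs}

\begin{theorem}\label{linear}
There is a universal constant $K$ such that, for every $S$ and every $X\in\TT(S)$, there is a real linear isomorphism $L:T_X\TT(S)\to\R^d$ with
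$$\|v\|\le \max_{1\le j\le d}|L_j(v)|\le K\|v\|$$
for all $v$, where $\|v\|$ is the Teichm\"uller norm.
\end{theorem}

\begin{proof}
By Proposition \ref{many} and \eqref{move}, we may assume that $X$ has a sparse graph, possibly empty, with $m+|\EE|\ge\eta N$. Choose a universal $M$ so large that the term $CN/M$ in Theorem \ref{stable} is at most $\eta N/2$. Then the integer $k$ of that theorem is at most $n=2m+|\EE|$. By Lemma \ref{ES}, Lemma \ref{split} and \eqref{W},
$$T_X\TT(S)\approx\HH\approx(\HH/W)\oplus\ell^\infty_n
=\big((\HH/W)\oplus\ell^\infty_k\big)\oplus\ell^\infty_{n-k}.$$
By Theorem \ref{stable} the right side is $\approx\ell^\infty_d$.
\end{proof}

\begin{theorem}\label{cube}
There are universal constants $r_0>0$ and $K'$ such that, for every $S$, every closed ball of radius $r\le r_0$ in $\TT(S)$ is $K'$-bi-Lipschitz homeomorphic to the cube $[-r,r]^d$ with the sup metric. A ball of any radius $r$ embeds in $\ell^\infty_d$ with bi-Lipschitz constant depending only on $r$.
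\end{theorem}

\begin{proof}
Let $X$ be the center of the ball. By Theorem \ref{linear} we may replace the norm of $B(\bar X)$ by a uniformly equivalent one which makes it isometric to $\ell^\infty_d$. The second assertion now follows from \S\ref{bers}(c).

For the first, put $h(\phi)=d_\TT(X,\beta^{-1}\phi)$. On a ball of universal radius about $0$, the function $h$ is $C$-Lipschitz and comparable to $\|\phi\|$. We claim that, on a smaller universal ball,
\begin{equation}\label{radial}
h(\phi)-h(t\phi)\ge\tfrac12(1-t)h(\phi)\qquad(0\le t\le1).
\end{equation}
Let $\mu$ be the extremal Beltrami coefficient for $\beta^{-1}\phi$, of norm $\kappa=\tanh h(\phi)\le1/2$. Let $\Psi(t)$ be the image under $\beta$ of the point defined by $t\mu$. Then $\Psi$ is holomorphic and bounded by $C$ on $|t|<1/\kappa$, with $\Psi(0)=0$ and $\Psi(1)=\phi$. By the Schwarz lemma $\|\Psi(t)/t\|\le C\kappa$. Cauchy's estimate for this function gives $\|\Psi(t)-t\phi\|\le C\kappa^2(1-t)$ on $[0,1]$. Hence
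$$h(t\phi)\le\operatorname{artanh}(t\kappa)+C\kappa^2(1-t)\le t\,h(\phi)+C(1-t)h(\phi)^2,$$
which proves \eqref{radial} when $h(\phi)$ is small.

Define $\Theta(\phi)=h(\phi)\phi/\|\phi\|$ and $\Theta(0)=0$. This map is $C$-Lipschitz. By \eqref{radial}, $h$ increases at rate at least $c$ along each ray. So for $r\le r_0$, the map $\Theta\circ\beta$ takes the ball of radius $r$ about $X$ bijectively onto $[-r,r]^d$.

To bound the inverse, write $\phi=s\xi$ and $\phi'=s'\xi'$ with $\xi,\xi'$ unit vectors, and put $\Delta=\|\Theta\phi-\Theta\phi'\|$. Then $|h(\phi)-h(\phi')|\le\Delta$ and $s\|\xi-\xi'\|\le Ch(\phi)\|\xi-\xi'\|\le C\Delta$. Moreover
$$c|s-s'|\le|h(s\xi')-h(s'\xi')|\le Cs\|\xi-\xi'\|+|h(\phi)-h(\phi')|\le C\Delta.$$
Thus $\|\phi-\phi'\|\le C\Delta$.
\end{proof}

\section{Geometric remarks}\label{remarks}

The dependence on $r$ in the last assertion of Theorem \ref{cube} cannot be removed. Teichm\"uller disks are isometrically embedded hyperbolic planes, so the number of 1-separated points in a ball of radius $r$ grows exponentially. In $\ell^\infty_d$ it grows polynomially.

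Nor can the constant $K$ be brought close to 1, even deep in a product region. By the Hahn--Banach theorem, a complex line in the tangent space is the range of a projection of norm 1. It is also a Euclidean plane, whose projection constant is $4/\pi$. Hence $K\ge4/\pi$ at every point.

Although Theorem \ref{linear} is real, it has a holomorphic consequence. Identify quasi-Fuchsian space with $\TT(S)\times\TT(\bar S)$, so that the Fuchsian groups are the points $(X,\bar X)$.

\begin{corollary}
There is a universal constant $K''$ with the following property. For every $S$ and every Fuchsian point, quasi-Fuchsian space has a holomorphic embedding in $\C^d$ which sends that point to $0$, and whose image contains the unit polydisk and lies in the polydisk of radius $K''$.
\end{corollary}

\begin{proof}
The complexification of the real space $B(X)$ is uniformly isomorphic, over $\C$, to $B(X)\oplus B(\bar X)$. By Theorem \ref{linear} it is also uniformly isomorphic to $\C^d$ with the sup norm. Compose with the product of the two Bers embeddings, use \S\ref{bers}(c), and rescale.
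\end{proof}

A complex linear version of Theorem \ref{linear} would give the same conclusion for $\TT(S)$ itself. Our argument does not yield one. The complex structure of $\HH$ is not given by a finite-range operator on cochains, and the elimination along forests in Lemma \ref{second} does not respect it. We leave this question open.

\end{document}
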